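# Menus, Competition, and Log-Concave Tastes

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies sellers who compete in unrestricted price–quality menus for consumers with private, brand-specific tastes. If the tastes for quality are independent and log-concave, a pure-strategy equilibrium exists. The result holds for any number of sellers, any asymmetries, and any convex costs, with or without additive brand shocks. It is a counterpart for nonlinear tariffs of the Caplin–Nalebuff theorem for prices. Profit is not concave and optimal menus may pool consumers, yet first-order conditions identify the global best response. Equilibrium qualities lie between the monopoly and the efficient levels. With correlated log-concave tastes and any number of product attributes, every smooth separating solution of the first-order conditions with positive margins is an equilibrium.

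## 1 Introduction

### 1.1 Motivation

A digital platform decides whether its sellers' product lines meet head to head. It can steer each consumer to one seller, or it can display all catalogs side by side. Any assessment of steering, or of a rule that limits it, needs the second case as a benchmark. In that benchmark several sellers post menus, and each consumer privately knows what quality is worth to her at each seller.

This benchmark has lacked an existence theorem. Bergemann and Bonatti (2023) solve their model when the platform shuts down competition. When organic links restore it, they derive necessary conditions for a symmetric equilibrium but do not show that there is one.

The difficulty is common in competitive nonlinear pricing. For single-product sellers, Caplin and Nalebuff (1991) proved that log-concave tastes guarantee a pure-strategy equilibrium. For menus, pure equilibria have been found in special cases, and they can fail to exist (Gomes, Lozachmeur, and Maestri, 2026).

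There are two obstacles. First, a seller's profit from each type is a margin times a market share, and both depend on the menu. The objective is therefore not concave. Second, incentive compatibility may force the seller to pool types, so the problem cannot be solved type by type. A seller could then have two distant best responses, which defeats the usual fixed-point argument.

### 1.2 Results

The main result is that a pure-strategy equilibrium exists whenever tastes for quality are independent and log-concave (Proposition 3). Sellers may differ in their costs, quality ranges, and taste distributions. No assumption rules out pooling or exclusion, and no assumption concerns an endogenous object.

The key step is a result on screening against a random outside option (Proposition 2). In a smooth version of the problem, any menu with nonnegative margins that satisfies the first-order conditions is the unique global optimum. The proof gives an explicit lower bound on the loss from every other menu. It also places each type's quality between the monopoly level and the efficient level.

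In the quadratic model of Bergemann and Bonatti with informed consumers, open competition gives every consumer at least the surplus she obtains under a managed campaign or under cohort targeting (Proposition 4).

The last result drops independence and allows any number of product attributes (Proposition 5). Under joint log-concavity, a smooth separating solution of the first-order conditions with positive margins is a global best response. This covers models in which all sellers face the same taste for quality.

Three limits should be kept in mind. Every consumer sees every menu, so captive off-platform consumers are not covered. Uniqueness of equilibrium is not claimed. With correlated tastes, the paper verifies candidate equilibria but does not prove existence.

### 1.3 Related Literature

The model with brand-specific tastes for quality is due to Bonatti (2011), who describes symmetric equilibria through differential equations. It puts the sellers of Mussa and Rosen (1978) in competition, and it underlies Section 6.2 of Bergemann and Bonatti (2023).

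The closest existence result I know is Ho (2026). There, sellers have zero costs and taste densities satisfy $2f+\theta f'>0$. Best responses are then posted prices, and the game reduces to price competition. That condition neither implies nor follows from log-concavity. With convex costs the reduction is unavailable, and equilibrium menus can contain a continuum of products.

Armstrong and Vickers (2001) and Rochet and Stole (2002) formulate competition as a choice of utility levels, as I do. They find cost-plus-fixed-fee equilibria in covered markets with a common taste for quality. Rochet and Stole also study a monopolist facing random participation. They show that pooling can occur, and they compare quality with the monopoly and efficient levels. Proposition 2 applies to that problem and establishes global optimality. Yang and Ye (2008) and Gomes, Lozachmeur, and Maestri (2026) study related models, the latter with two quality types.

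Other existence theorems address different settings. Monteiro and Page (2008) and Carmona and Fajardo (2009) obtain equilibria in mixed strategies. Chade and Swinkels (2021) obtain pure equilibria with one-dimensional types and sufficiently differentiated firms. Nocke and Schutz (2018) treat multiproduct pricing under independence of irrelevant alternatives, a property that heterogeneous tastes for quality generally violate.

Three ideas are borrowed. The use of Prékopa's theorem to control demand comes from Caplin and Nalebuff (1991). Ironing comes from Myerson (1981). The contact-point and Jacobian argument for Proposition 5 is modeled on the Alexandrov–Bakelman–Pucci method, as used by Cabré (2008) for the isoperimetric inequality.

## 2 Model

**Sellers and Consumers.** There are $J$ sellers. Seller $j$ can produce any quality in $Q_j=[0,\bar q_j]$ at cost $c_j(q)\ge0$. The cost is continuous and convex, with $c_j(0)=0$. A consumer buys at most one product. Buying quality $q$ from seller $j$ at price $p$ gives her
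$$\theta_jq-p+\varepsilon_j,$$
and buying nothing gives her $\varepsilon_0$.

**Information.** The consumer privately observes $(\theta,\varepsilon)$. The following assumption is maintained until Section 6.

**Assumption 1 (Log-Concave Tastes).** The tastes $\theta_1,\dots,\theta_J$ and the vector $\varepsilon=(\varepsilon_0,\dots,\varepsilon_J)$ are mutually independent. Each $\theta_j$ has a log-concave density $f_j$. The vector $\varepsilon$ is either zero or has a log-concave density.

Let $F_j$ be the distribution function of $\theta_j$, and define
$$r_j=\frac{1-F_j}{f_j},\qquad S_j(t)=\max_{q\in Q_j}\,[tq-c_j(q)].$$
Prékopa's (1973) theorem states that integrating a log-concave function over some of its variables leaves it log-concave. In particular, $r_j$ is nonincreasing, and convolutions preserve log-concavity.

**Timing and Equilibrium.** Sellers simultaneously post lower semicontinuous tariffs $P_j:Q_j\to\mathbb R\cup\{+\infty\}$. The consumer then picks a best option, with ties broken in any measurable way. The solution concept is Nash equilibrium in pure strategies.

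A tariff matters only through its indirect utility
$$U_j(\theta_j)=\max_{q\in Q_j}\,[\theta_jq-P_j(q)].$$
Unless the seller offers nothing, in which case $U_j\equiv-\infty$, this is a convex function on $\mathbb R$ with slopes in $Q_j$. Every such function comes from a tariff, and I call it a *menu*. For almost every $\theta_j$, the preferred quality is $U_j'(\theta_j)$ and the seller's margin is
$$\pi_{U_j}(\theta_j)=\theta_jU_j'(\theta_j)-c_j(U_j'(\theta_j))-U_j(\theta_j).$$
By convex conjugacy, all prices cover cost if and only if $U_j\le S_j$. Let $\mathcal U_j$ be the set of menus with $U_j\le S_j$, and let $\bar{\mathcal U}_j=\mathcal U_j\cup\{-\infty\}$. By the Arzelà–Ascoli theorem, $\bar{\mathcal U}_j$ is compact and metrizable under pointwise convergence.

**Lemma 1 (Undominated Menus).**

1. For any tariffs, the event that seller $j$ has a positive margin and ties for the best option has probability zero.
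2. Every tariff of seller $j$ is weakly dominated by an element of $\bar{\mathcal U}_j$.
3. Profits are continuous on $\prod_j\bar{\mathcal U}_j$. They still converge if, along with the menus, the densities vary with $\int(1+|\theta|)\,|f_j^n-f_j|\to0$ and the shocks are $\varepsilon+t_nZ$, where $t_n\to0$ and $Z$ is an independent standard normal vector.

**Discussion.** Assumption 1 allows normal, uniform, exponential, and logistic tastes, and their truncations to intervals. The brand shocks may be logit or correlated probit. The preferences in Bergemann and Bonatti (2023) correspond to $\varepsilon=0$, $c_j(q)=q^2/2$, and identically distributed tastes.

The model also allows for platform data. Suppose the platform announces a consumer's cohort to all sellers and Assumption 1 holds within each cohort. Then the results apply cohort by cohort.

## 3 A First Example: Three Sellers

Let $J=3$, $\varepsilon=0$, and $c_j(q)=q^2/2$ on $[0,6]$. Let each $\theta_j$ be uniform on $[2,6]$.

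**Proposition 1 (Three Sellers and Uniform Tastes).** It is an equilibrium for every seller to post $P(q)=2q+q^2/3$. Type $\theta$ then chooses $q^*(\theta)=\frac32(\theta-2)$ and obtains $U^*(\theta)=\frac34(\theta-2)^2$.

All proofs are in the Appendix. Quality in this equilibrium lies between the monopoly level $\max\{0,2\theta-6\}$ and the efficient level $\theta$.

Against these rivals, a seller who offers utility $u\in[0,12]$ wins with probability $H(u)=u/12$. The menu $tU^*$, for $t\in[0,1]$, therefore earns $At^2-Bt^3$ with $A,B>0$. Thus profit fails to be concave even here.

The proof replaces $U$ by $\int_0^UH$, integrates by parts, and maximizes type by type. This works because the example has no pooling. With pooling, the convexity constraint on $U$ binds, and the change of variable need not preserve it.

## 4 Residual Demand and Ironing

### 4.1 Residual Demand

Fix the rivals' menus and drop the index $j$. A seller who offers utility $u$ wins with probability
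$$H(u)=\Pr\Big[\max\big\{\varepsilon_0,\ \max_{k\ne j}\,(U_k(\theta_k)+\varepsilon_k)\big\}-\varepsilon_j\le u\Big].$$
By independence and Lemma 1, a menu with nonnegative margins earns
$$\Pi(U)=\int f(\theta)\,H(U(\theta))\,\pi_U(\theta)\,d\theta. \tag{1}$$
If $H$ is continuous, this formula holds for every menu.

Incentive compatibility makes each rival's $U_k$ convex, which is what Prékopa's theorem requires.

**Lemma 2 (Residual Demand).** Whatever tariffs the rivals post, $H$ is log-concave.

### 4.2 Best Responses

**Definition 1 (Regular Problem).** Problem (1) is *regular* if the following hold:

- The cost $c$ is strictly convex.
- The support of $f$ is a compact interval $[\theta_L,\theta_H]$, on which $\ln f$ is $C^2$ and concave.
- The function $H$ is positive, $\ln H$ is $C^2$ and concave, and $h=H'/H>0$.

Fix a menu $U^*$ with margin $\pi$. Define the density of buyers $D$, the shadow cost of rents $\gamma$, and the virtual value $\sigma$ by
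$$D=fH(U^*),\qquad D(\theta)\gamma(\theta)=\int_\theta^{\theta_H}D\,[1-h(U^*)\pi],\qquad \sigma=\theta-\gamma. \tag{2}$$

Let $\tau$ be the ironed version of $\sigma$ with weight $D$. That is, view $\int_{\theta_L}^\theta D\sigma$ as a function of $\int_{\theta_L}^\theta D$, and let $\tau$ be the slope of its convex envelope. Because $\sigma$ is continuous, $\tau$ is continuous and nondecreasing. The function
$$\Lambda(\theta)=\int_{\theta_L}^\theta D\,(\sigma-\tau)$$
is nonnegative and vanishes at $\theta_L$ and $\theta_H$. The components of $\{\Lambda>0\}$ are the *ironing intervals*, and $\tau$ is constant on each. At all other interior points, $\sigma=\tau$.

The first-order conditions are
$$\gamma(\theta_L)=0\qquad\text{and}\qquad (U^*)'=S'(\tau)\ \text{ a.e. on }[\theta_L,\theta_H]. \tag{3}$$
The first says that a uniform price change does not pay. The second says that quality maximizes ironed virtual surplus.

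**Proposition 2 (Best Responses).** In a regular problem, a menu $U^*$ with nonnegative margins is optimal if and only if it satisfies (3). In that case:

1. The ironed virtual value satisfies $\theta-r(\theta)\le\tau(\theta)\le\theta$ for all $\theta\in[\theta_L,\theta_H]$.
2. Every menu $U$ satisfies
$$\Pi(U^*)-\Pi(U)\ \ge\ \int_{\theta_L}^{\theta_H} f(\theta)\int_{U^*(\theta)}^{U(\theta)}\big[H(U(\theta))-H(x)\big]\,dx\,d\theta. \tag{4}$$
In particular, the optimal menu is unique on $[\theta_L,\theta_H]$.

The dangerous deviations are those that change the quality sold to a pool. Such a deviation gains customers at one end of the pool and loses them at the other. It thereby changes the weights under which the pool was optimal.

The two log-concavity assumptions control this effect together. Log-concavity of $H$ makes the deviation, suitably measured, convex from one side. Part 1 shows that a pool is never longer than the inverse hazard rate, so $f$ cannot fall too fast across it.

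## 5 Equilibrium Menus

Call the sellers *symmetric* if they share $Q_j$, $c_j$, and $f_j$, and if permuting them leaves the distribution of $\varepsilon$ unchanged.

**Proposition 3 (Existence of Equilibrium).** Under Assumption 1, the game has a pure-strategy Nash equilibrium with the following properties.

1. All prices cover cost.
2. For each seller $j$ with a nonempty menu and almost every $\theta_j$ in the support, the quality $U_j'(\theta_j)$ maximizes $\tau q-c_j(q)$ over $Q_j$ for some $\tau\in[\theta_j-r_j(\theta_j),\,\theta_j]$.
3. If the sellers are symmetric, so is the equilibrium.

Regularity is not required here. The proof finds equilibria of regular games and passes to the limit.

Part 2 compares qualities type by type. A monopolist in Mussa and Rosen (1978) uses $\tau=\theta_j-r_j(\theta_j)$, and efficiency requires $\tau=\theta_j$. Equilibrium quality lies between the two, however unequal the sellers are.

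**Consumer Surplus.** Now take $J\ge2$ symmetric sellers with $\varepsilon=0$, $c(q)=q^2/2$, and tastes supported on $[\theta_L,\theta_H]\subset[0,\bar q]$.

**Proposition 4 (Value of Open Competition).** In the symmetric equilibrium of Proposition 3, a consumer whose highest taste is $\theta$ obtains at least
$$U^M(\theta)=\int_{\theta_L}^\theta\max\{0,\,x-r(x)\}\,dx.$$

Compare this with Bergemann and Bonatti (2023, Propositions 3, 5, and 7) when all consumers know their values. Let $\lambda<1$ be the platform's share of consumers. Under a managed campaign, the consumer's rent is the same integral with $r$ replaced by
$$\frac{1-F^J}{(1-\lambda)JF^{J-1}f}.$$
Under cohort targeting, the factor $1-\lambda$ is absent. Since $1-F^J\ge JF^{J-1}(1-F)$, both expressions are at least $r$. Every consumer therefore weakly prefers open competition to either regime.

## 6 Correlated Tastes and Many Attributes

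Now let qualities and tastes be vectors in $\mathbb R^n$, with utility $\theta_j\cdot q-p+\varepsilon_j$. Sellers post compact sets of quality–price pairs. Suppose that $\theta_j$ and a vector $z$ of other characteristics have a joint log-concave density, and that every $\theta_k$ and $\varepsilon_k$ is affine in $(\theta_j,z)$. This allows arbitrary correlation, including the common taste $\theta_1=\dots=\theta_J$ of Rochet and Stole (2002).

Let $D(\theta,u)$ be the density of consumers with $\theta_j=\theta$ who buy from $j$ when offered utility $u$. The best alternative to $j$, net of $\varepsilon_j$, is convex in $(\theta_j,z)$. By Prékopa's theorem, $D$ is therefore jointly log-concave. When $D$ is continuous, profit is
$$\Pi(U)=\int_\Theta D(\theta,U(\theta))\,\pi_U(\theta)\,d\theta,\qquad \pi_U=\theta\cdot\nabla U-c(\nabla U)-U.$$

Assume that $\Theta$ is compact and convex, with nonempty interior, $C^1$ boundary, and outer normal $\nu$. Assume that $c$ is $C^2$ on $\mathbb R^n$ with positive definite Hessian.

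**Proposition 5 (Separating Menus).** Let $D$ be continuous and log-concave on $\Theta\times\mathbb R$. Let $U^*\in C^2(\Theta)$ have positive definite Hessian and margin $\pi^*>0$ on $\Theta$. Suppose $D$ is positive and $C^1$ near the graph of $U^*$. Put $D^*(\theta)=D(\theta,U^*(\theta))$ and $\gamma=\theta-\nabla c(\nabla U^*)$. If
$$\operatorname{div}(D^*\gamma)=\pi^*\,\partial_uD(\theta,U^*)-D^*\ \text{ in }\Theta,\qquad \gamma\cdot\nu=0\ \text{ on }\partial\Theta, \tag{5}$$
then $U^*$ maximizes $\Pi$ over all menus.

Conditions (5) are the Euler–Lagrange equation and its natural boundary condition. A profile in which each menu meets these hypotheses against the others is therefore a Nash equilibrium. No second-order condition needs to be checked.

To see the idea, consider a single product. Multiplying the first-order margin by $t$ multiplies log-concave demand by at most $e^{1-t}$, and $te^{1-t}\le1$. The proof matches each type under a deviating menu with a type under $U^*$ so that this same inequality applies to every matched pair.

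## 7 Conclusion

With independent tastes for quality, the log-concavity assumption that supports equilibrium in prices also supports equilibrium in menus. This gives the study of platforms a competitive benchmark with asymmetric sellers and unrestricted product lines, together with bounds on quality and consumer surplus.

Two questions remain open. One is uniqueness of equilibrium. The other is existence with correlated tastes, where Proposition 5 handles separating menus but not pooling ones.

## Appendix

### Proof of Lemma 1

*Part 1.* If $\varepsilon$ has a density, condition on $\theta$. If $\varepsilon=0$, the best alternative to $j$ is a variable $W\ge0$ independent of $\theta_j$. On $\{U_j'>0\}$, the function $U_j$ is strictly increasing, so $U_j(\theta_j)=W$ has probability zero. On $\{U_j'=0\}$ the margin is $-U_j$, so a positive margin implies $U_j<0\le W$.

*Part 2.* Replace $P_j$ by $\max\{P_j,c_j\}$. A type with a positive margin keeps her item and her utility. By Part 1, her contribution to profit is unchanged. Every other type contributed at most zero and now contributes at least zero.

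*Part 3.* When $j$ sells, it beats the outside option. Its realized profit therefore lies between $0$ and $\bar q_j|\theta_j|+|\varepsilon_j-\varepsilon_0|+|Z_j-Z_0|$ once $|t_n|\le1$. This bound lets us replace the densities $f_k^n$ by $f_k$ with vanishing error.

If $U_j^n\to-\infty$, realized profit is eventually zero almost surely. Otherwise the slopes, and hence the margins, converge almost everywhere by convexity. Where the limiting margin is positive, the indicator of a sale converges almost surely by Part 1. Dominated convergence completes the proof. ∎

### Proof of Proposition 1

The tariff covers cost on $[0,6]$ and induces $q^*$ and $U^*$. Against it, $H(u)=u/12$ on $[0,12]$, with $H=0$ below and $H=1$ above. Let $K(u)=\int_0^uH$.

For any $U\in\mathcal U$,
$$\theta U'-(U')^2/2\le\tfrac12(6-\theta)U'+(q^*)^2/2.$$
Integration by parts gives
$$4\Pi(U)\le\int_2^6\Big[\tfrac12K(U)+H(U)\big(\tfrac12(q^*)^2-U\big)\Big]d\theta-2K(U(2)),$$
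with equality at $U^*$.

As a function of $u=U(\theta)$, the integrand is zero for $u\le0$. It equals $u(q^*)^2/24-u^2/16$ on $[0,12]$ and decreases afterward. Its maximum is at $u=(q^*)^2/3=U^*(\theta)$. Finally, $K(U(2))\ge0=K(U^*(2))$. ∎

### Proof of Lemma 2

The set of $(u,\theta_{-j},\varepsilon)$ on which the inequality defining $H$ holds is convex. Multiply its indicator by the log-concave density of $(\theta_{-j},\varepsilon)$, or of $\theta_{-j}$ if $\varepsilon=0$. Then apply Prékopa's theorem. ∎

### Proof of Proposition 2

Write $q=(U^*)'$ and $a=f'/f$. Let $h$ stand for $h(U^*(\theta))$. Both $a$ and $h$ are nonincreasing in $\theta$. By (2),
$$(D\gamma)'=D(h\pi-1),\qquad\gamma(\theta_H)=0. \tag{6}$$
If $k$ is bounded and nondecreasing on an interval at whose ends $\Lambda$ vanishes, then on that interval
$$\int\Lambda'k=-\int\Lambda\,dk\le0. \tag{7}$$

**Step 1: Necessity.** Let $U^*$ be optimal. Adding a constant to $U^*$ gives $\int D(h\pi-1)=0$, which is $\gamma(\theta_L)=0$.

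Let $\tilde U$ be a menu with slope $\tilde q=S'(\tau)$, and let $v=\tilde U-U^*$. By convexity of $c$, the margin of $U^*+tv$ is at least $(1-t)\pi+t\pi_{\tilde U}$ for $t\in[0,1]$. Differentiating the resulting lower bound on profit at $t=0$ and using (6),
$$\begin{aligned}
0&\ge\int D\big[(h\pi-1)v+\theta v'-c(\tilde q)+c(q)\big]\\
&=\int D\big[\tau\tilde q-c(\tilde q)-\tau q+c(q)\big]+\int\Lambda'(\tilde q-q).
\end{aligned}$$
We have $\int\Lambda'\tilde q=0$ because $\tilde q$ is constant on ironing intervals. Also $\int\Lambda'q\le0$ by (7). The remaining integrand is nonnegative, so it vanishes almost everywhere. Strict convexity of $c$ gives $q=\tilde q$ almost everywhere.

**Step 2: Signs.** From now on assume (3) and $\pi\ge0$. Then $q$ and $\pi$ are continuous, and $\gamma$ is $C^1$.

Since $c(q)=\tau q-S(\tau)$ and $q=S'(\tau)$, we have $d\pi=(\theta-\tau)\,dq$ as Stieltjes measures. The atomless measure $dq$ gives no mass to ironing intervals, so $d\pi=\gamma\,dq$. Define $w=\pi-q\gamma$. Together with (6), this gives
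$$w'=-q\gamma',\qquad\gamma'=-1-a\gamma+hw. \tag{8}$$
In particular, $\gamma$ is $C^2$.

*(a) $\gamma\ge0$.* Suppose $\gamma<0$ on a maximal interval. Then $\gamma$ vanishes at both of its ends. On this interval $\pi$ and $h$ are nonnegative and nonincreasing. By (6), $(D\gamma)'$ can change sign only from positive to negative. Hence $D\gamma\ge0$ there, a contradiction.

*(b) $w\ge0$.* We have $w(\theta_L)=\pi(\theta_L)\ge0$. If $w$ is ever negative, there is $\theta_1<\theta_H$ with $w(\theta_1)<0$ and $w'(\theta_1)<0$. By (8) and (a), $\gamma'(\theta_1)>0$ and $a(\theta_1)<0$.

To the right of $\theta_1$, as long as $\gamma'>0$, both $w$ and $a$ stay negative. There
$$\gamma''=-a'\gamma-a\gamma'+h'w-hq\gamma'\ge-hq\gamma',$$
where $h'\le0$ is the derivative in $\theta$. So $H(U^*)\gamma'$ is nondecreasing, and $\gamma'$ stays positive up to $\theta_H$. Then $\gamma(\theta_H)>0$, contradicting (6).

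*(c) $\gamma\le r$.* By (8) and (b), $(f\gamma)'=f(hw-1)\ge-f$. Integrate from $\theta$ to $\theta_H$.

*(d) Ironing intervals.* Let $(\alpha,\beta)$ be one. On it, $\tau$ is a weighted average of $\sigma(\theta)\le\theta$, so $\tau<\beta$. If $\beta=\theta_H$, then $\Lambda'(\theta_H)=D(\theta_H)(\theta_H-\tau)>0$. This is impossible because $\Lambda\ge0=\Lambda(\theta_H)$.

Hence $\beta$ is interior and $\sigma(\beta)=\tau$. Also $\sigma(\alpha)\ge\tau$, because $\Lambda'(\alpha)\ge0$. For $\theta\in[\alpha,\beta]$ it follows that
$$0\le\theta-\alpha\le\theta-\tau\le\gamma(\beta)\le r(\beta)\le r(\theta). \tag{9}$$
Together with (a), (c), and continuity, this proves Part 1.

Since $r'=-1-ar\le0$, we have $1+a(\theta)t\ge0$ for all $t\in[0,r(\theta)]$. Thus on $(\alpha,\beta)$,
$$1+a(\theta-\tau)\ge0,\qquad a\ge-\frac1{\theta-\alpha}. \tag{10}$$
Finally, $m:=\pi-q(\theta-\tau)$ is nonincreasing on $[\alpha,\beta]$, where $\pi$, $q$, and $\tau$ are constant. Since $m(\beta)=w(\beta)$, we get $m\ge0$ there.

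**Step 3: The loss from a deviation.** Take any menu $U$ and put $v=U-U^*$. Define
$$X(u,x)=\int_0^x\frac{H(u+z)}{H(u)}\,dz,\qquad\chi=X(U^*,v),\qquad\rho=\frac{H(U)}{H(U^*)},\qquad\psi=\rho v'.$$
The function $X$ is increasing and convex in $x$. It is nonincreasing in $u$, for either sign of $x$, because $H$ is log-concave. Hence
$$E:=-\partial_uX(U^*,v)=h\chi-\rho+1\ge0,\qquad\chi'=\psi-qE. \tag{11}$$

The inequality $c(U')\ge\tau U'-S(\tau)$ gives $\pi_U\le\pi-v+(\theta-\tau)v'$. Also $D(\theta-\tau)=D\gamma+\Lambda'$. Therefore
$$\Pi(U^*)-\Pi(U)\ge\int D\big[\pi(1-\rho)+\rho v-\gamma\psi\big]-\int\Lambda'\psi.$$
By (11), (6), and $\gamma(\theta_L)=0$,
$$\int D\gamma\psi=\int D\gamma qE-\int D(h\pi-1)\chi.$$
Substituting,
$$\Pi(U^*)-\Pi(U)\ge\int D(\rho v-\chi)+\int\big(DwE-\Lambda'\psi\big). \tag{12}$$

The first integral is the right side of (4). Outside the ironing intervals, $\Lambda'=0$ almost everywhere and $DwE\ge0$. It remains to show that, on each ironing interval $(\alpha,\beta)$,
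$$I:=\int_\alpha^\beta\big(DwE-\Lambda'\psi\big)\ge0.$$

**Step 4: Pools.** On $[\alpha,\beta]$ the menu $U^*$ is affine, so $v$ is convex. If $q=0$, then $\psi=H(U)U'/H(U^*)$ is nondecreasing, and (7) gives $I\ge0$. So let $q>0$.

Take $\theta'<\theta$ in $[\alpha,\beta]$, with $v$ differentiable at $\theta$. Use, in turn, that $X$ is nonincreasing in $u$, that $X$ is convex in $x$, and that $v$ is convex:
$$\chi(\theta')\ge X\big(U^*(\theta),v(\theta')\big)\ge\chi(\theta)+\rho(\theta)\big(v(\theta')-v(\theta)\big)\ge\chi(\theta)-\psi(\theta)(\theta-\theta'). \tag{13}$$

Let $\bar\chi$ be the convex envelope of the Lipschitz function $\chi$ on $[\alpha,\beta]$. Put $g=\chi-\bar\chi\ge0$. Then $\bar\chi$ is Lipschitz and $g(\alpha)=g(\beta)=0$. I claim that
$$\psi-\bar\chi'\ge\frac{g}{\theta-\alpha}\quad\text{a.e.} \tag{14}$$
Almost everywhere on $\{g=0\}$ we have $\bar\chi'=\chi'\le\psi$, by (11). If $g(\theta)>0$, let $\theta'$ be the left end of the component of $\{g>0\}$ containing $\theta$. The envelope is affine on that component, so
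$$\chi(\theta')=\bar\chi(\theta)-\bar\chi'(\theta)(\theta-\theta').$$
Then (13) gives $(\psi-\bar\chi')(\theta-\theta')\ge g(\theta)$. Since $\theta'\ge\alpha$, this proves (14).

Now put $Y=Dw/q=D\pi/q-D\gamma$. Then $DwE=Y(\psi-\chi')$ and $Y-\Lambda'=Dm/q$. Hence
$$DwE-\Lambda'\psi=\frac{Dm}{q}(\psi-\bar\chi')-Yg'-\Lambda'\bar\chi'.$$
Using $D'=D(a+hq)$ and (6),
$$Y'=D\Big(1+\frac{a\pi}{q}\Big)=D\big(1+a(\theta-\tau)\big)+\frac{aDm}{q}.$$
Integrate $-Yg'$ by parts and apply (7) to $\bar\chi'$:
$$I\ge\int_\alpha^\beta\frac{Dm}{q}\big(\psi-\bar\chi'+ag\big)+\int_\alpha^\beta D\big(1+a(\theta-\tau)\big)g.$$
Both integrands are nonnegative, by (10), (14), and $m\ge0$. This proves (4).

Because $H$ is strictly increasing, the right side of (4) is positive unless $U=U^*$ on $[\theta_L,\theta_H]$. So (3) is sufficient, and the optimum is unique. ∎

### Proof of Proposition 3

**Step 1: Regular games.** For each $n$, perturb the game in three ways:

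- Let $f_j^n$ be the convolution of $f_j$ with the $N(0,n^{-2})$ density, restricted to $[-n,n]$ and normalized.
- Let $c_j^n(q)=c_j(q)+q^2/n$.
- Let the shocks be $\varepsilon+Z/n$.

The perturbed game satisfies Assumption 1. Against any rivals, $H$ is log-concave by Lemma 2. It is also the distribution function of a random variable plus the independent normal variable $-Z_j/n$. It is therefore smooth, with $H>0$ and $H'>0$. So every best-response problem is regular.

Let $\bar{\mathcal U}_j^n\subset\bar{\mathcal U}_j$ be the strategy sets defined by the costs $c_j^n$. By Lemma 1, best responses within these sets exist, have a closed graph, and are optimal among all tariffs. The empty menu is never a best response, because the tariff $c_j^n+1$ earns positive profit.

By compactness, all of seller $j$'s best responses lie in a set $\{U\in\mathcal U_j^n:U(0)\ge-L_n\}$ for some finite $L_n$. This set is convex, and it is compact under locally uniform convergence. By Proposition 2, the best responses to a given profile all agree on $[-n,n]$. Profit depends only on this restriction, so they form a convex set.

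The Fan–Glicksberg theorem states that a closed-graph correspondence with nonempty convex values, from a nonempty compact convex subset of a locally convex space to itself, has a fixed point. It yields an equilibrium $U^n$. With symmetric sellers, apply it to one seller's best response to a common rival menu to obtain a symmetric $U^n$.

**Step 2: The limit.** Pass to a subsequence along which $U^n\to U$ in $\prod_j\bar{\mathcal U}_j$. We have $f_j^n\to f_j$ almost everywhere, and the first absolute moments converge. Scheffé's lemma gives $\int(1+|\theta|)|f_j^n-f_j|\to0$.

Replacing $c_j^n$ by $c_j$ raises any profit by between $0$ and $\bar q_j^2/n$. So under the costs $c_j$, no deviation from $U^n$ gains more than $\bar q_j^2/n$. By Part 3 of Lemma 1, no deviation from $U$ within $\bar{\mathcal U}_j$ is profitable. By Part 2, no other tariff is profitable either. Thus $U$ is an equilibrium with prices that cover cost. It is symmetric if every $U^n$ is.

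**Step 3: Qualities.** Suppose $U_j$ is finite. Let $\theta$ be an interior point of the support of $f_j$ at which $U_j$ is differentiable. Then $(U_j^n)'(\theta)\to U_j'(\theta)$ and $r_j^n(\theta)\to r_j(\theta)$.

By Proposition 2, $(U_j^n)'(\theta)$ maximizes $\tau^nq-c_j^n(q)$ for some $\tau^n\in[\theta-r_j^n(\theta),\theta]$. Taking a convergent subsequence of $\tau^n$ gives Part 2. ∎

### Proof of Proposition 4

Let $U$ be the equilibrium menu. It is nonempty, since otherwise a seller would gain by entering. Put $\varphi=\theta-r$ and $\varphi_+=\max\{\varphi,0\}$. Proposition 3 gives $U'\ge\varphi_+$ almost everywhere. It therefore suffices to show that $U\ge0$ wherever $\varphi>0$.

Suppose not. Then $U(\theta_L)<0$, so $H(0)>0$, while $H(u)=0$ for $u<0$. Let $K(u)=\int_0^uH$. For any menu $V$ with nonnegative margins and $V(\theta_L)\le0$, integrating $(1-F)(K(V))'$ by parts gives
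$$\Pi(V)=\int f\Big[H(V)\big(\varphi V'-\tfrac12(V')^2-V\big)+K(V)\Big].$$
The bracket is at most $G(\theta,V(\theta))$, with equality when $V'=\varphi_+$, where
$$G(\theta,u)=H(u)\big(\tfrac12\varphi_+^2-u\big)+K(u)=\int_{(-\infty,u]}\big(\tfrac12\varphi_+^2-x\big)\,dH(x).$$

The function $G(\theta,\cdot)$ is nondecreasing up to $\varphi_+^2/2$. Because $r$ is nonincreasing, $U^M\le\varphi_+^2/2$. This also shows that $U^M$ has nonnegative margins.

The deviation $V=\max\{U,U^M\}$ therefore weakly raises the bracket almost everywhere. Where $U<0<\varphi$, it raises the bracket from zero to at least $H(0)\varphi^2/2>0$. That set has positive measure, contradicting equilibrium. ∎

### Proof of Proposition 5

Take any compact menu, with indirect utility $U$ defined on $\mathbb R^n$. Raising below-cost prices to cost does not lower profit. Raising all prices by a small $\delta>0$ changes profit arbitrarily little, because $D$ is continuous. So we may assume that every item has margin at least $\delta$.

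For $s\in\Theta$, write
$$q^*=\nabla U^*(s),\qquad \sigma=\nabla c(q^*)=s-\gamma,\qquad B=\sigma\cdot q^*-c(q^*)=\max_q\,[\sigma\cdot q-c(q)].$$
With $\nabla\sigma$ denoting the Jacobian matrix,
$$\pi^*=\gamma\cdot q^*+B-U^*,\qquad\nabla\pi^*=(\nabla^2U^*)\gamma,\qquad\nabla B=(\nabla\sigma)^{\top}q^*,\qquad U(\sigma)\le B-\delta.$$

**Step 1: Matching types.** Fix $\theta\in\operatorname{int}\Theta$ and $t\ge0$. Maximize
$$G_t(s)=\theta\cdot q^*(s)-c(q^*(s))-t\pi^*(s)$$
over $s\in\Theta$. Its gradient is $(\nabla^2U^*)(\theta-\sigma-t\gamma)$.

At a maximizer on the boundary, the gradient would be a nonnegative multiple of $\nu$. Positive definiteness would then give $(\theta-\sigma-t\gamma)\cdot\nu\ge0$. Since $\gamma\cdot\nu=0$, this means $(\theta-s)\cdot\nu\ge0$, which is impossible for interior $\theta$.

So every maximizer is interior and satisfies $\theta=\sigma+t\gamma$. At such a point the gradient is differentiable, with derivative $-(\nabla^2U^*)M$, where
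$$M=I+(t-1)\nabla\gamma=(1-t)\nabla\sigma+tI.$$
This derivative is symmetric and negative semidefinite. Hence $M$ has real nonnegative eigenvalues.

For $t=0$ we get $\theta=\nabla c(q^*(s))$, so $\max G_0=\max_q[\theta\cdot q-c(q)]>U(\theta)$. The maximum of $G_t$ is continuous in $t$ and tends to $-\infty$. Choose $t>0$ with $\max G_t=U(\theta)$. At a maximizer $s$,
$$\theta=\sigma+t\gamma,\qquad U(\sigma+t\gamma)=(1-t)B+tU^*(s). \tag{15}$$

**Step 2: The Jacobian.** For fixed $s$, the function $t\mapsto U(\sigma+t\gamma)-(1-t)B-tU^*$ is convex and is at most $-\delta$ at $t=0$. It thus has at most one positive zero $t(s)$, where its one-sided slopes are at least $\delta/t(s)$. It follows that $t(\cdot)$ is defined on an open subset of $\operatorname{int}\Theta$ and is locally Lipschitz there.

Put $T(s)=\sigma+t(s)\gamma$. Let $C$ be the set of $s$ at which:

- $T(s)\in\operatorname{int}\Theta$;
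- $M$, evaluated at $t(s)$, has real nonnegative eigenvalues;
- $t$ is differentiable, and $U$ is differentiable at $T(s)$.

By Step 1 and Rademacher's theorem, $T(C)$ contains almost all of $\Theta$.

Fix $s\in C$, and let $q=\nabla U(T(s))$ and $k=\gamma\cdot q+B-U^*$. By (15) and the definition of $B$,
$$tk=(T-\sigma)\cdot q+B-U(T)\ge\pi_U(T)>0.$$
We have $\nabla T=M+\gamma(\nabla t)^\top$. Differentiating the second equation in (15) gives $M^\top(q-q^*)=-k\nabla t$. Therefore
$$\det\nabla T=\det M+(\nabla t)^\top\operatorname{adj}(M)\,\gamma=\Big(1-\frac{(q-q^*)\cdot\gamma}{k}\Big)\det M=\frac{\pi^*}{k}\det M.$$
Applying $x\le e^{x-1}$ to each eigenvalue of $M$,
$$\pi_U(T)\,|\det\nabla T|\le t\,\pi^*\,e^{(t-1)\operatorname{div}\gamma}. \tag{16}$$

**Step 3: Log-concavity.** By (15),
$$(T,U(T))-(s,U^*)=(t-1)\,(\gamma,\ \gamma\cdot q^*-\pi^*).$$
At $(s,U^*(s))$, the derivative of $\ln D$ in the direction $(\gamma,\gamma\cdot q^*-\pi^*)$ is
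$$\gamma\cdot\nabla\ln D^*-\pi^*\,\partial_uD/D^*=-1-\operatorname{div}\gamma,$$
by (5). Concavity of $\ln D$ gives
$$D(T,U(T))\le D^*\,e^{-(t-1)(1+\operatorname{div}\gamma)}.$$
Multiply this by (16) and apply the area formula for locally Lipschitz maps:
$$\Pi(U)\le\int_CD(T,U(T))\,\pi_U(T)\,|\det\nabla T|\,ds\le\int_CD^*\pi^*\,te^{1-t}\,ds\le\Pi(U^*).\qquad ∎$$
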